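\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{fact}[teo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\AC}{\mathrm{AC}}

\title[Non-integrability in families and stable ergodicity]{Quantitative non-integrability in families of partially hyperbolic diffeomorphisms and applications to stable ergodicity}
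\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that stable accessibility is $C^r$-dense, for $2\le r\le\infty$, among center bunched partially hyperbolic diffeomorphisms. The center may have any dimension, and neither dynamical coherence nor pinching is assumed. The proof combines templates for the strong foliations, taken along the parameter of a family, with a dimension count. By the theorem of Burns and Wilkinson, the stable ergodicity conjecture of Pugh and Shub follows for center bunched diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d$. A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are a $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero bundles, a Riemannian metric, and positive continuous functions $\nu,\hat\nu,\gamma,\hat\gamma$ with $\nu,\hat\nu<1$, such that
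\begin{equation}\label{eq:PH}
\|Df\,v^s\|<\nu<\gamma<\|Df\,v^c\|<\hat\gamma^{-1}<\hat\nu^{-1}<\|Df\,v^u\|
\end{equation}
at every point, for all unit vectors $v^s,v^c,v^u$ in the respective bundles. It is \emph{center bunched} if these choices can be made so that
\begin{equation}\label{eq:CB}
\nu<\gamma\hat\gamma\qquad\text{and}\qquad\hat\nu<\gamma\hat\gamma .
\end{equation}
The bundles $E^s$ and $E^u$ integrate to the strong foliations $\cW^s$ and $\cW^u$.

Pugh and Shub \cite{PS} conjectured that stable ergodicity is $C^r$-dense among volume preserving partially hyperbolic diffeomorphisms. They proposed to obtain it from the following strong form of joint non-integrability of $\cW^s$ and $\cW^u$.

\begin{defi}
The \emph{accessibility class} $\AC_f(x)$ is the set of points joined to $x$ by a path made of finitely many legs, each inside a leaf of $\cW^s$ or of $\cW^u$. We say that $f$ is \emph{accessible} if it has only one class, and \emph{stably accessible} if all diffeomorphisms $C^1$-close to $f$ are accessible.
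\end{defi}

Their program consists of two further conjectures: accessibility implies ergodicity, and stable accessibility is $C^r$-dense, whether or not a volume is preserved. Burns and Wilkinson \cite{BW} proved the first for center bunched diffeomorphisms. We prove the second under the same hypothesis.

\begin{teo}\label{thm:main}
Let $r\in\{2,3,\dots,\infty\}$. Let $\cG$ be the space of all $C^r$ diffeomorphisms of $M$, or of those preserving a given smooth volume, or of those preserving a given smooth symplectic form. Among the center bunched partially hyperbolic elements of $\cG$, the stably accessible ones form a $C^1$-open and $C^r$-dense set.
\end{teo}

A volume preserving diffeomorphism is \emph{stably ergodic} if all volume preserving $C^2$ diffeomorphisms $C^1$-close to it are ergodic. Together with \cite{BW}, Theorem \ref{thm:main} has the following consequence.

\begin{teo}\label{thm:ergodic}
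For $r\in\{2,3,\dots,\infty\}$, stable ergodicity is $C^1$-open and $C^r$-dense among volume preserving, center bunched, partially hyperbolic $C^r$ diffeomorphisms.
\end{teo}

The proof also shows that the failure of stable accessibility has infinite codimension. See Corollary \ref{cor:codim} for the precise statement.

In the $C^1$ topology, density of stable accessibility is due to Dolgopyat and Wilkinson \cite{DW}, and density of stable ergodicity to Avila, Crovisier and Wilkinson \cite{ACW}. These two results need no bunching. In the $C^r$ topology, the case $\dim E^c=1$, where center bunching is automatic, was settled in \cite{HHU,BHHTU}. When $\dim E^c=2$, accessibility is an open property \cite{AV}, and its density was obtained for certain dynamically coherent systems in \cite{HS,LP}. In arbitrary center dimension, the closest result known to us is that of Leguil and Zhang \cite{LZ}, which builds on \cite{Z}. They prove that stable ergodicity is prevalent near center bunched diffeomorphisms that are dynamically coherent and strongly pinched, and that have either a uniformly compact center foliation or $C^1$ center-stable and center-unstable foliations. Theorem \ref{thm:ergodic} retains only center bunching from this list.

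We do not remove center bunching, so the conjectures of Pugh and Shub are not settled here for diffeomorphisms that fail \eqref{eq:CB}. In the proof of Theorem \ref{thm:main} this condition serves only to sum the series in Proposition \ref{prop:template}.

Part of our argument resembles the approach of Eskin, Potrie and Zhang \cite{EPZ} to quantitative non-integrability, which develops the templates of Tsujii and of Tsujii and Zhang \cite{T,TZ}. There, the variation of the strong stable leaves along an unstable leaf is recorded by a \emph{template}. The template obeys an affine transformation law, and it gives the leading term of the gap in a quadrilateral even though the holonomies are only H\"older. In this analogy, the parameter of a family plays the role of the unstable leaf. First order templates are enough for our purpose, and we prove directly what we need about them. They say nothing about where a given $su$-path ends, but they determine the \emph{difference} between the endpoints for two nearby parameters. The main new step is a dimension count which extracts an open accessibility class from such differences. It compares $d+1$ parameters at once and rests on the inequality $(d+1)(d-1)<d^2$.

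Several other ingredients have earlier sources. Perturbations at the corners of short paths near a non-periodic point, followed by a degree argument, come from \cite{DW}. Variation of holonomies with a parameter, topological dimension, and exclusion of parameters are used in \cite{Z,LZ}. The role of bunching for holonomies goes back to \cite{PSW}, and locally invariant plaques replace dynamical coherence as in \cite{BW}. The idea of playing nearby exceptional parameters against each other appears in Wu's work on projections \cite{Wu}.

\section{Setting and main technical result}

\subsection{Strong foliations and degenerate points}

Conditions \eqref{eq:PH} and \eqref{eq:CB} persist under $C^1$-small perturbations, with the same metric and functions. If $f$ is center bunched, so is $f^{-1}$. We use the stable manifold theorem in the following form (see \cite{HPS}).

\begin{fact}\label{fact:cont}
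The spaces $E^s_g(x)$, $E^c_g(x)$, $E^u_g(x)$, and the local leaves of $\cW^s_g$ and $\cW^u_g$ through $x$ as $C^1$ disks, depend continuously on $x$ and on the partially hyperbolic diffeomorphism $g$ in the $C^1$ topology.
\end{fact}

The saturation of an open set by a foliation is open, so an accessibility class with non-empty interior is open. As $M$ is connected, a diffeomorphism which is not accessible has a class with empty interior.

\begin{defi}
A point $x$ is \emph{degenerate} for $g$ if there are $g_n\to g$ in the $C^1$ topology and $x_n\to x$ such that each $\AC_{g_n}(x_n)$ has empty interior.
\end{defi}

\subsection{The local statement}

Given vector fields $V_1,\dots,V_p$ and $a\in\R^p$, we write $V_a=\sum_l a_lV_l$, and we let $\varphi_a$ be the time one map of $V_a$. Thus $\varphi_a^{-1}=\varphi_{-a}$.

\begin{teo}\label{thm:technical}
Let $f$ be a center bunched partially hyperbolic $C^2$ diffeomorphism, let $x_*$ be a non-periodic point, and let $p\ge d$. There are $C^\infty$ vector fields $V_1,\dots,V_p$, a neighborhood $B$ of $x_*$, and $\rho>0$ with the following property.

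Let $k\ge0$, let $\Sigma\subset\R^k$ be bounded, and let $(h_\sigma)_{\sigma\in\Sigma}$ be $C^2$ diffeomorphisms at $C^2$-distance at most $\rho$ from $f$, with $\sigma\mapsto h_\sigma$ Lipschitz for the $C^1$-distance. Then
\[
\cD=\{(\sigma,a,x)\in\Sigma\times[-\rho,\rho]^p\times B:\ x\text{ is degenerate for }\varphi_a\circ h_\sigma\}
\]
has upper box dimension at most $k+2d$.

The fields can be chosen to preserve a given smooth volume, or a given smooth symplectic form.
\end{teo}

Note that the bound does not depend on $p$. The fields are constructed in \S\ref{s:charts}. In \S\ref{s:templates} and \S\ref{s:QNI} we compute how the endpoint of a path varies with $a$. The proof is completed in \S\ref{s:flat}.

\subsection{Applications}

\begin{cor}\label{cor:codim}
Let $f\in\cG$ be partially hyperbolic and center bunched, and let $\ell\ge1$. There are $q>\ell$ and a smooth family of $C^\infty$ diffeomorphisms $\psi_a\in\cG$, defined for $a$ near $0\in\R^q$ and with $\psi_0=\mathrm{id}$, such that
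\[
\{a:\ \psi_a\circ f\text{ is not stably accessible}\}
\]
has upper box dimension at most $q-\ell$.
\end{cor}

\begin{proof}
Put $p=2d+\ell$. A leaf of $\cW^s_f$ contains at most one periodic point, so every local stable leaf contains a point $x_*$ to which Theorem \ref{thm:technical} applies. Choose a compact neighborhood $B'$ of $x_*$ in the interior of the corresponding $B$. By Fact \ref{fact:cont} and compactness of $M$, we can select finitely many such pairs $B_i'\subset B_i$, $1\le i\le J$, so that every stable leaf of every $g$ that is $C^1$-close to $f$ meets $\bigcup_iB'_i$. If such a $g$ is not stably accessible, it is a limit of diffeomorphisms having a class with empty interior. Hence $g$ has a degenerate point in some $B_i'$.

Let $\varphi^i$ be the family associated with $B_i$. Put $q=Jp$ and, for $a=(a^1,\dots,a^J)$,
\[
\psi_a=\varphi^1_{a^1}\circ\dots\circ\varphi^J_{a^J}.
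\]
Fix $i$, let $\sigma=(a^j)_{j\ne i}$, and let $\chi_\sigma=\varphi^1_{a^1}\circ\dots\circ\varphi^{i-1}_{a^{i-1}}$. Then
\[
\chi_\sigma^{-1}\circ(\psi_a\circ f)\circ\chi_\sigma=\varphi^i_{a^i}\circ h_\sigma,\qquad
h_\sigma=\varphi^{i+1}_{a^{i+1}}\circ\dots\circ\varphi^J_{a^J}\circ f\circ\chi_\sigma .
\]
The family $h_\sigma$ is continuous in $C^2$ and Lipschitz in $C^1$, and $h_0=f$. If $a$ is small and $\psi_a\circ f$ has a degenerate point in $B_i'$, then $\varphi^i_{a^i}\circ h_\sigma$ has one in $B_i$. By Theorem \ref{thm:technical}, these $a$ form a set of upper box dimension at most $(J-1)p+2d=q-\ell$. Take the union over $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Openness holds by definition. The exceptional set in Corollary \ref{cor:codim} has empty interior, and $\psi_a\circ f\to f$ in $C^r$ as $a\to0$. This gives density.
\end{proof}

Since center bunching is $C^1$-open, Theorem \ref{thm:ergodic} follows from Theorem \ref{thm:main} and the next result.

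\begin{teo}[Burns--Wilkinson {\cite[Theorem 0.1]{BW}}]
A volume preserving $C^2$ diffeomorphism which is partially hyperbolic, center bunched and accessible is ergodic, and has the Kolmogorov property.
\end{teo}

\begin{remark}
Theorem \ref{thm:ergodic} applies, for example, on a $C^1$-neighborhood of the product of any volume preserving Anosov diffeomorphism with the identity of any closed connected manifold. It also applies near any toral automorphism having eigenvalues both on and off the unit circle. No relation between the hyperbolic rates is needed in either case.
\end{remark}

\section{Charts and local perturbations}\label{s:charts}

We fix $f$, $x_*$ and $p$ as in Theorem \ref{thm:technical} for the rest of the paper.

\subsection{Charts}

Choose a smooth chart sending $x_*$ to $0\in\R^d$, in which the three bundles at $x_*$ become orthogonal coordinate subspaces $E^s_*,E^c_*,E^u_*$. If a volume or a symplectic form is given, we also require it to have constant coefficients. We write $z=z^s+z^c+z^u$ for $z\in\R^d$, and $z^{cu}=z^c+z^u$.

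Embed $M$ in some $\R^D$ so that near $x_*$ the embedding is this chart, with values in $\R^d\times\{0\}$. The usual construction with charts and bump functions does this, provided the other charts avoid a neighborhood of $x_*$. Differences of points, and the norm $|\cdot|$, are taken in $\R^D$.

A map $g:M\to M$ is extended to $\R^D$ by precomposing it with the nearest point projection onto $M$ and multiplying by a fixed cutoff equal to $1$ near $M$. This operation is linear and bounded in the $C^0$, $C^1$ and $C^2$ norms. For $x\in M$, the derivative $Dg(x)$ vanishes on the normal space. We denote by $P^u$ and $P^{cu}$ the projections of $\R^D$ onto $E^u_g(x)$ and $E^{cu}_g(x)=E^c_g(x)\oplus E^u_g(x)$, along the remaining bundles and the normal space. They commute with $Dg$.

\subsection{A model staircase}

Let $\cQ$ be the closed Euclidean unit ball in the space of $d\times p$ matrices. Fix unit vectors $e^s\in E^s_*$ and $e^u\in E^u_*$, and an orthonormal basis $e_1,\dots,e_c$ of $E^c_*$. Put $m=pc$, and enumerate the pairs $(l,\alpha)\in\{1,\dots,p\}\times\{1,\dots,c\}$ as $(l_i,\alpha_i)$, $1\le i\le m$. For $t\in\cQ$, let $\tau_i(t)\in[-1,1]$ be the $e_{\alpha_i}$-coordinate of the $l_i$-th column of $t$. The \emph{model staircase} has corners
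\[
z_0=0,\qquad z_{2i-1}(t)=z_{2i-2}(t)+10e^s,\qquad z_{2i}(t)=q_i+\tau_i(t)e^u,
\]
where $q_i=10i(e^s+e^u)$. Its legs are alternately parallel to $e^s$ and $e^u$. The odd corners are at distance at least $9$ from all the $q_i$.

Choose smooth vector fields $Y_i$ on $\R^d$, supported in the ball of radius $3$ around $q_i$, such that
\[
Y_i(q_i+\tau e^u)=\tau e_{\alpha_i}\qquad(|\tau|\le1).
\]
They can be chosen to preserve the given form. Indeed, center the coordinates at $q_i$, and let $\beta$ be a cutoff equal to $1$ on the ball of radius $2$. In the volume case, let $u,w$ be the coordinates along $e^u,e_{\alpha_i}$, put $H=\beta u^2/2$, and take $Y_i=(\partial_uH)e_{\alpha_i}-(\partial_wH)e^u$. For a symplectic form $\omega$, choose a symmetric bilinear form $S$ with $S(e^u,\cdot)=\omega(e_{\alpha_i},\cdot)$, and define $Y_i$ by $\omega(Y_i,\cdot)=d(\beta S(z,z)/2)$.

Put $\bar V_l=\sum_{i:\,l_i=l}Y_i$ and $\bar V_a=\sum_la_l\bar V_l$. By construction,
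\begin{equation}\label{eq:model}
\sum_{i=1}^m\big(\bar V_a(z_{2i}(t))-\bar V_a(z_{2i-1}(t))\big)=\sum_{i=1}^m a_{l_i}\tau_i(t)e_{\alpha_i}=(ta)^c .
\end{equation}

For small $\rho>0$, the fields and the neighborhood in Theorem \ref{thm:technical} will be
\[
V_l(z)=\rho\,\bar V_l(z/\rho),\qquad B=\{z\in\R^d:|z|\le\rho^2\}.
\]
Let $U\subset\R^d$ be the ball of radius $40m\rho$ around $0$. The fields are supported in $\frac12U$. The time one map $\bar\varphi_a$ of $\bar V_a$ is smooth in $(a,z)$, and $\varphi_a(z)=\rho\bar\varphi_a(z/\rho)$. Hence, for $a,a'\in[-\rho,\rho]^p$,
\begin{equation}\label{eq:phibounds}
\begin{gathered}
\|\varphi_a-\mathrm{id}\|_{C^1}\le C\rho,\qquad \|\varphi_a\|_{C^2}\le C,\\
\|\varphi_{a'}-\varphi_a\|_{C^0}\le C\rho|a'-a|,\qquad \|\varphi_{a'}-\varphi_a\|_{C^1}\le C|a'-a|,
\end{gathered}
\end{equation}
and, for $z,z'\in U$,
\begin{equation}\label{eq:phi}
\varphi_{a'}(z')-\varphi_a(z)=z'-z+V_{a'-a}(z)+O\big(\rho|z'-z|+\rho^2|a'-a|\big).
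\end{equation}

\begin{remark}[Constants]
From now on $\rho$ is sufficiently small, and $o(\cdot)$ refers to the limit $\rho\to0$. The constants $C$ and the bounds in $O(\cdot)$ and $o(\cdot)$ may depend on $f$, $x_*$, $p$ and the fixed choices of chart, embedding and model fields. They may also depend on a constant $K$ appearing in the hypotheses of a statement. They are uniform in everything else.
\end{remark}

\subsection{Pairs of nearby maps}

\begin{defi}\label{def:pair}
Let $0<\delta\le\rho$, and put
\[
\eps=\rho\delta .
\]
A \emph{$\delta$-pair} consists of maps $g=\varphi_a\circ h$ and $g'=\varphi_{a'}\circ h'$, where $h,h'$ are at $C^2$-distance at most $\rho$ from $f$, and
\[
a,a'\in[-\rho,\rho]^p,\qquad |a'-a|_\infty\le\delta,\qquad\|h'-h\|_{C^1}\le\eps .
\]
Its \emph{reversal} consists of $\check g=\varphi_{-a}\circ h^{-1}$ and $\check g'=\varphi_{-a'}\circ h'^{-1}$.
\end{defi}

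Primed points will always be iterated by $g'$, and unprimed points by $g$. We write $\check x=\varphi_{-a}(x)$ and $\check x'=\varphi_{-a'}(x')$. Since $\check g=\varphi_a^{-1}\circ g^{-1}\circ\varphi_a$, the map $x\mapsto\check x$ sends unstable leaves of $g$ to stable leaves of $\check g$, and similarly for $g'$. Reversing twice gives back the original pair.

\begin{lemma}\label{lem:pair}
There is an integer $T=T(\rho)$, tending to infinity as $\rho\to0$, such that every $\delta$-pair has the following properties.
\begin{enumerate}
\item The maps $g,g'$ are $O(\rho)$-close to $f$ in $C^1$, and their $C^2$ norms are at most $C$.
\item We have $\|g'-g\|_{C^0}\le C\eps$ and $\|g'-g\|_{C^1}\le C\delta$.
\item For $0\le n<T$, the restriction of $g'-g$ to $g'^n(U)$ is $C\eps$-Lipschitz.
\end{enumerate}
The same holds for the reversal, with $f^{-1}$ in place of $f$.
\end{lemma}

\begin{proof}
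Items (i) and (ii) follow from \eqref{eq:phibounds}. For each fixed $n\ge0$, the images of $g'^n(U)$ under $h$ and $h'$ shrink to $f^{n+1}(x_*)\ne x_*$ as $\rho\to0$. For small $\rho$ they are therefore disjoint from $U$, and then $g'-g=h'-h$ on $g'^n(U)$. This gives (iii). The same proof applies to the reversal, because the $C^2$ bounds give $\|h'^{-1}-h^{-1}\|_{C^1}\le C\eps$.
\end{proof}

The arguments of \S\ref{s:templates} use a $\delta$-pair only through Lemma \ref{lem:pair}, \eqref{eq:phibounds} and \eqref{eq:phi}. They therefore apply to reversals too.

For $x\in U$, let $W^s_{g,\loc}(x)$ be the piece of stable leaf through $x$ that is a graph over the ball of radius $400m\rho$ around $x^s$ in $E^s_*$. Define $W^u_{g,\loc}(x)$ in the same way. By Fact \ref{fact:cont}, these graphs have slope $o(1)$.

We will use the following consequence of the contraction principle, and its analogue for unstable leaves. Let $G$ be a $\frac12$-Lipschitz graph over $E^c_*\oplus E^u_*$ that meets $U$. Then $G\cap W^s_{g,\loc}(x)$ is a single point, which depends continuously on $x$ and $G$. If both sets pass within distance $\lambda$ of a point $y$, their intersection is within $C\lambda$ of $y$.

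\section{Templates along the parameter}\label{s:templates}

We fix a $\delta$-pair $(g,g')$. Our aim is to continue each leg of an $su$-path of $g$ to a leg for $g'$, and to compute the resulting displacement in the center direction.

\subsection{Orbits that separate at a central rate}

By \eqref{eq:PH} and \eqref{eq:CB}, there is a smooth function $b$ on $M$ such that
\begin{equation}\label{eq:b}
\max\{1,\hat\gamma^{-1}\}<b<\min\{\hat\nu^{-1},\gamma/\nu\}.
\end{equation}
We fix one such function for $f$, and one for $f^{-1}$. Write $b_n(x)=\prod_{j=0}^{n-1}b(g^jx)$, and define $\nu_n$ and $\gamma_n$ likewise. With $\theta=\max(\nu b/\gamma)<1$, we have
\begin{equation}\label{eq:theta}
\nu_nb_n\le\theta^n\gamma_n,\qquad\gamma_n\le b_n .
\end{equation}

\begin{defi}
The point $x'$ \emph{follows $x$ forward}, with constant $K$, if
\[
|g'^nx'-g^nx|\le K\eps\,b_n(x)\qquad\text{for all }n\ge0 .
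\]
It \emph{follows $x$ backward} if $\check x'$ follows $\check x$ forward for the reversal.
\end{defi}

Either condition implies $|x'-x|=O(\eps)$. Such points are supplied by the following version of the plaque family theorem, proved in Appendix \ref{app:plaques}.

\begin{lemma}\label{lem:plaques}
For each $x\in U$ there is a $\frac14$-Lipschitz graph $D^+(x)\subset\R^d$ over $E^s_*\oplus E^c_*$, depending continuously on $x$ and passing within $C\eps$ of $x$, such that every $x'\in D^+(x)\cap U$ satisfies
\[
|g'^nx'-g^nx|\le C(\eps+|x'-x|)\,b_n(x)\qquad\text{for all }n\ge0 .
\]
\end{lemma}

Let $\check D^+$ be the corresponding family for the reversal, and put
\[
D^-(x)=\varphi_{a'}\big(\check D^+(\check x)\big).
\]
By \eqref{eq:phibounds}, this is a $\frac12$-Lipschitz graph over $E^c_*\oplus E^u_*$, which depends continuously on $x$ and passes within $C\eps$ of $x$. Points of $D^+(x)$ at distance $O(\eps)$ from $x$ follow $x$ forward. Points of $D^-(x)$ at distance $O(\eps)$ from $x$ follow $x$ backward.

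\subsection{The transformation law}

Consider two stable legs, one for each map. That is, let $x,y,x',y'\in U$ satisfy $y\in W^s_{g,\loc}(x)$ and $y'\in W^s_{g',\loc}(x')$. Denote their orbits by $x_n,y_n,x_n',y_n'$. The \emph{stable template} of the two legs is the sequence
\[
\cT_n=(y_n'-y_n)-(x_n'-x_n),\qquad n\ge0 .
\]
It is a finite difference analogue, in the direction of the parameter, of the first order template of \cite{EPZ}.

\begin{prop}\label{prop:template}
If $x'$ follows $x$ forward with constant $K\ge1$, then
\[
|\cT_n|\le C(\eps+|\cT_0|)\,b_n(x)\quad\text{for all }n\ge0,\qquad |\cT_0^{cu}|\le o(1)\,(\eps+|\cT_0|).
\]
\end{prop}

\begin{proof}
All products $\nu_n,\gamma_n,b_n$ are evaluated at $x$. Put $\Delta_n=y_n-x_n$ and $\Delta_n'=y_n'-x_n'$, so that $\cT_n=\Delta_n'-\Delta_n$.

The inequalities \eqref{eq:PH} are strict. So there is a constant $\kappa>0$ such that, for both $g$ and $g'$, the norm of the derivative on the stable bundle at $z'$ is less than $\nu(z)$ whenever $|z'-z|\le2\kappa$. Let $N$ be the first integer with $K\eps b_N>\kappa$. For $n<N$ we have $|x'_n-x_n|\le\kappa$. Both legs have length $O(\rho)$, and induction on their lengths gives
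\begin{equation}\label{eq:legs}
|\Delta_n|+|\Delta_n'|\le C\rho\,\nu_n\qquad(0\le n\le N).
\end{equation}
In particular, by the choice of $N$,
\begin{equation}\label{eq:last}
|\cT_N|\le C\rho\,\eps\,\nu_Nb_N .
\end{equation}

For $n<N$, write $\cT_{n+1}$ as the sum of the three terms
\begin{align*}
\mathrm{I}&=(g'-g)(y_n')-(g'-g)(x_n'),\\
\mathrm{II}&=\big(g(x_n'+\Delta_n')-g(x_n')\big)-\big(g(x_n+\Delta_n')-g(x_n)\big),\\
\mathrm{III}&=g(x_n+\Delta_n')-g(x_n+\Delta_n).
\end{align*}
By Lemma \ref{lem:pair}(ii) and \eqref{eq:legs}, we have $|\mathrm{I}|\le C\delta|\Delta_n'|\le C\eps\nu_n$. If $n<T$, Lemma \ref{lem:pair}(iii) improves this to $|\mathrm I|\le C\rho\eps\nu_n$. The $C^2$ bound on $g$ gives
\[
|\mathrm{II}|\le C|x_n'-x_n|\,|\Delta_n'|\le C\rho\eps\,\nu_nb_n,\qquad
|\mathrm{III}-Dg(x_n)\cT_n|\le C\rho\,\nu_n|\cT_n| .
\]
Put $S=\max_{0\le n\le N}|\cT_n|/b_n$. We have obtained the transformation law
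\begin{equation}\label{eq:law}
\cT_{n+1}=Dg(x_n)\cT_n+R_n,\qquad |R_n|\le C\nu_nb_n\big(\eps\mathbf 1_{n\ge T}+\rho\eps+\rho S\big).
\end{equation}

We solve the center-unstable part of \eqref{eq:law} backward from time $N$. For $j\ge n$, the inverse of $Dg^{j-n}$ restricted to $E^{cu}_g(x_n)$ has norm at most $C\gamma_n/\gamma_j$. Using \eqref{eq:theta} and \eqref{eq:last}, we get
\begin{equation}\label{eq:cu}
|P^{cu}\cT_n|\le C\gamma_n\Big(\frac{|\cT_N|}{\gamma_N}+\sum_{j=n}^{N-1}\frac{|R_j|}{\gamma_{j+1}}\Big)\le Cb_n\big(\theta^T\eps+\rho\eps+\rho S\big).
\end{equation}
We solve the complementary part forward from time $0$. As $b_n$ is increasing and $n\nu_n$ is bounded,
\[
|(I-P^{cu})\cT_n|\le C\nu_n\Big(|\cT_0|+\sum_{j=0}^{n-1}\frac{|R_j|}{\nu_{j+1}}\Big)\le Cb_n\big(|\cT_0|+\eps+\rho S\big).
\]
Together, these estimates give $S\le C(|\cT_0|+\eps)+C\rho S$. Hence $S\le C(|\cT_0|+\eps)$ for small $\rho$.

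This is the first assertion for $n\le N$. For $n>N$ it holds because $M$ is bounded and $\eps b_n>\kappa/K$. The second assertion follows from \eqref{eq:cu} with $n=0$, since $\theta^T=o(1)$, and since on $\R^d$ the projection $P^{cu}$ at $x$ is $o(1)$-close to $z\mapsto z^{cu}$.
\end{proof}

\subsection{Continuation of one leg}

\begin{prop}\label{prop:leg}
Let $x,y\in\frac12U$ and $x'\in U$.
\begin{enumerate}
\item Suppose that $y\in W^s_{g,\loc}(x)$ and that $x'$ follows $x$ forward with constant $K$. Let $y'$ be the point of $W^s_{g',\loc}(x')\cap D^-(y)$. Then
\[
(y'-y)^c=(x'-x)^c+o(\eps).
\]
\item Suppose that $y\in W^u_{g,\loc}(x)$ and that $x'$ follows $x$ backward with constant $K$. Let $y'$ be the point of $W^u_{g',\loc}(x')\cap D^+(y)$. Then
\[
(y'-y)^c=(x'-x)^c+\big(V_{a'-a}(y)-V_{a'-a}(x)\big)^c+o(\eps).
\]
\end{enumerate}
In each case, $y'$ follows $y$ both forward and backward, with a constant depending only on $K$.
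\end{prop}

\begin{proof}
(i) We have $|x'-x|=O(\eps)=o(\rho)$, and local leaves have slope $o(1)$. So both $W^s_{g',\loc}(x')$ and $D^-(y)$ pass within $o(\rho)$ of $y$. Thus $y'\in U$, and Proposition \ref{prop:template} applies. It gives
\begin{equation}\label{eq:onestep}
|(y'-y)^{cu}-(x'-x)^{cu}|\le o(1)\,(\eps+|y'-y|).
\end{equation}
Since $y'\in D^-(y)$, we also have
\[
|(y'-y)^s|\le C\eps+\tfrac12|(y'-y)^{cu}|.
\]
These two inequalities imply $|y'-y|\le C\eps$. The formula now follows from \eqref{eq:onestep}. Moreover, $y'$ follows $y$ backward, as it is a point of $D^-(y)$ at distance $O(\eps)$ from $y$.

By Proposition \ref{prop:template} again,
\[
|y_n'-y_n|\le|x_n'-x_n|+|\cT_n|\le C\eps\,b_n(x).
\]
The function $\log b$ is Lipschitz and $\sum_n|y_n-x_n|\le C$, so $b_n(x)\le Cb_n(y)$. Therefore $y'$ follows $y$ forward.

(ii) Reversal exchanges stable and unstable leaves, forward and backward following, and the families $D^+$ and $D^-$. We may thus apply (i) to $\check x,\check y,\check x',\check y'$. We find that $y'$ follows $y$ in both directions and that
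\[
(\check y'-\check y)^c=(\check x'-\check x)^c+o(\eps).
\]
By \eqref{eq:phi}, we have $\check y'-\check y=y'-y-V_{a'-a}(y)+o(\eps)$, and the same holds for $x$. This gives the formula.
\end{proof}

\section{Quantitative non-integrability of staircases}\label{s:QNI}

\begin{defi}
A map $\Phi:\cQ\to U$ is an \emph{endpoint map} for $(g,x)$ if there are finitely many continuous maps $x_0,\dots,x_n:\cQ\to U$, with $x_0\equiv x$ and $x_n=\Phi$, such that for each $i\ge1$ either $x_i(t)\in W^s_{g,\loc}(x_{i-1}(t))$ for all $t$, or $x_i(t)\in W^u_{g,\loc}(x_{i-1}(t))$ for all $t$.
\end{defi}

In this section subscripts number the corners of a path. The image of an endpoint map lies in $\AC_g(x)$.

Let $g$ be as in Definition \ref{def:pair}, and let $x\in B$. We copy the model staircase as follows. Start at $x_0=x$. For $1\le i\le m$, let $x_{2i-1}(t)$ be the point of $W^s_{g,\loc}(x_{2i-2}(t))$ with $s$-component $\rho z^s_{2i-1}(t)$. Then let $x_{2i}(t)$ be the point of $W^u_{g,\loc}(x_{2i-1}(t))$ with $u$-component $\rho z^u_{2i}(t)$. Since the local leaves have slope $o(1)$,
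\begin{equation}\label{eq:corners}
x_i(t)=\rho z_i(t)+o(\rho)\in\tfrac12U .
\end{equation}
We denote the resulting endpoint map $x_{2m}$ by $\Phi_{g,x}$.

We know nothing about the center component of $\Phi_{g,x}$ beyond \eqref{eq:corners}. The next proposition computes its variation with $a$, and is the form of quantitative non-integrability that we need. It is essential that the error is uniform in $\delta$.

\begin{prop}\label{prop:QNI}
Let $(g,g')$ be a $\delta$-pair, let $x\in B$, and let $\tilde x\in U$ satisfy $|\tilde x-x|\le d\eps$. There are an endpoint map $\Phi'$ for $(g',\tilde x)$ and a vector $w\in\R^d$ such that, uniformly for $t\in\cQ$,
\[
\Phi'(t)-\Phi_{g,x}(t)=w+\rho\,t(a'-a)+o(\eps).
\]
\end{prop}

\begin{proof}
First move from $\tilde x$ along $W^u_{g',\loc}(\tilde x)$ to its intersection $\hat x$ with $D^+(x)$. This point is $O(\eps)$-close to $x$, so it follows $x$ forward. Next move along $W^s_{g',\loc}(\hat x)$ to its intersection $x_0'$ with $D^-(x)$. By Proposition \ref{prop:leg}(i) with $y=x$, the point $x_0'$ follows $x$ in both directions. It does not depend on $t$. Put $w=(x_0'-x)^c$.

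Now apply Proposition \ref{prop:leg} to the $2m$ legs of the staircase in turn. This gives corners $x_i'(t)$ of a path for $g'$. They depend continuously on $t$, and they follow $x_i(t)$ in both directions. The constants stay bounded because the number of legs is fixed. By \eqref{eq:corners} and the definition of the fields,
\[
V_{a'-a}(x_i(t))=\rho\,\bar V_{a'-a}(z_i(t))+o(\eps).
\]
Adding the formulas of Proposition \ref{prop:leg} and using \eqref{eq:model}, we obtain
\[
(x'_{2m}(t)-x_{2m}(t))^c=w+\rho\,(t(a'-a))^c+o(\eps).
\]

It remains to adjust the other two components. The point
\[
y(t)=\Phi_{g,x}(t)+w+\rho\,t(a'-a)
\]
is $O(\eps)$-close to $x'_{2m}(t)$. Append a stable leg of $g'$ ending at the point with $s$-component $y^s(t)$. Then append an unstable leg ending at the point with $u$-component $y^u(t)$. These legs have length $O(\eps)$ and slope $o(1)$, so each changes the remaining components by $o(\eps)$. The final endpoint $\Phi'(t)$ is continuous in $t$ and equals $y(t)+o(\eps)$.
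\end{proof}

\section{Open classes or flatness: Proof of Theorem \ref{thm:technical}}\label{s:flat}

\subsection{A toy case}

Suppose that the endpoint maps were smooth in $t$ and satisfied exactly $\Phi_a(t)=\Phi_0(t)+ta$. Take affinely independent parameters $a_0,\dots,a_d$. The differences $\Phi_{a_j}-\Phi_{a_0}$, for $1\le j\le d$, together form a map of rank $d^2$. If each $\Phi_{a_j}$ had rank at most $d-1$, this rank would be at most $(d+1)(d-1)=d^2-1$. So one of the $d+1$ parameters has an open class, whatever $\Phi_0$ is.

Our endpoint maps are only continuous, and the formula holds only approximately. We therefore need a substitute for the rank that is stable under uniform approximation.

\subsection{Thin maps}

\begin{defi}
A continuous map from a compact space to $\R^d$ is \emph{thin} if it is a uniform limit of continuous maps whose images have empty interior.
\end{defi}

A thin map stays thin if we precompose it with a continuous map, translate it, or multiply it by a constant.

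\begin{lemma}\label{lem:degthin}
Let $g$ be as in Definition \ref{def:pair}. If $x$ is degenerate for $g$, then every endpoint map for $(g,x)$ is thin.
\end{lemma}

\begin{proof}
Take $g_n\to g$ in $C^1$ and $x^{(n)}\to x$ such that $\AC_{g_n}(x^{(n)})$ has empty interior. Copy the given family of paths using the local leaves of $g_n$, starting at $x^{(n)}$. End each stable leg at the same $s$-component as the original leg, and each unstable leg at the same $u$-component. By Fact \ref{fact:cont}, for large $n$ the new corners are well defined and continuous in $t$, and they converge uniformly to the original ones. The new endpoint maps take values in $\AC_{g_n}(x^{(n)})$.
\end{proof}

\begin{lemma}\label{lem:topology}
Let $\mathbb B$ be the closed unit ball of $(\R^d)^d$, and let $\Psi_0,\dots,\Psi_d:\mathbb B\to\R^d$ be continuous. Suppose that the map
\[
\Psi=(\Psi_1-\Psi_0,\dots,\Psi_d-\Psi_0)
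\]
satisfies $|\Psi(S)-S|\le\frac12$ for all $S\in\mathbb B$. Then some $\Psi_j$ is not thin.
\end{lemma}

\begin{proof}
We first note that a thin map is a uniform limit of continuous maps with image in a finite union of affine hyperplanes. This is the classical sweeping argument of dimension theory (cf. \cite{HW}). It suffices to treat a map whose image has empty interior. Take a fine cubical grid, and in the interior of each cube choose a point outside the image. Project radially from this point to the boundary of the cube. These projections are the identity on the faces, so they define a continuous map on the image. It moves points by at most the diameter of a cube. Since the image is compact, only finitely many cubes are involved.

Suppose that all the $\Psi_j$ are thin. Replace them by such approximations, close enough that $|\Psi(S)-S|\le\frac34$. The image of $(\Psi_0,\dots,\Psi_d)$ now lies in a finite union of affine subspaces of dimension $(d+1)(d-1)=d^2-1$. The image of $\Psi$ is a linear image of this set, so it has Lebesgue measure zero in $\R^{d^2}$.

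On the other hand, if $|S_0|\le\frac14$, then $S\mapsto S-\Psi(S)+S_0$ maps $\mathbb B$ into itself. By Brouwer's theorem it has a fixed point, at which $\Psi(S)=S_0$. So the image of $\Psi$ contains a ball, a contradiction.
\end{proof}

\subsection{Flatness of the degenerate parameters}

\begin{prop}\label{prop:flat}
Given $\eta>0$, the following holds if $\rho$ is small enough. Let $0<\delta\le\rho$, and let $g_j=\varphi_{a_j}\circ h_j$, for $0\le j\le d$, be such that each $(g_0,g_j)$ is a $\delta$-pair. Suppose that $x_j\in B$ is degenerate for $g_j$ and that $|x_j-x_0|\le d\eps$. Then the $p\times d$ matrix $A$ with columns $(a_j-a_0)/\delta$, $1\le j\le d$, has smallest singular value less than $\eta$.
\end{prop}

\begin{proof}
Put $\Phi_0=\Phi_{g_0,x_0}$ and $w_0=0$. For $1\le j\le d$, Proposition \ref{prop:QNI} gives an endpoint map $\Phi_j$ for $(g_j,x_j)$ and a vector $w_j$ such that
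\begin{equation}\label{eq:differences}
\Phi_j(t)-w_j-\Phi_0(t)=\eps\,tA_j+o(\eps),
\end{equation}
where $A_j$ is the $j$-th column of $A$. The same map $\Phi_0$ appears for every $j$.

Suppose that the smallest singular value of $A$ is at least $\eta$. Then $A$ has a left inverse $A^+$ of operator norm at most $1/\eta$. Regard $S\in\mathbb B$ as a $d\times d$ matrix, and put $t(S)=\eta SA^+$. Then $t(S)\in\cQ$ and $t(S)A=\eta S$. Define
\[
\Psi_j(S)=\frac{\Phi_j(t(S))-w_j}{\eta\eps},\qquad0\le j\le d .
\]
All these maps are thin, by Lemma \ref{lem:degthin}. By \eqref{eq:differences}, $\Psi_j(S)-\Psi_0(S)$ differs from the $j$-th column of $S$ by $o(1)/\eta$. For small $\rho$ this contradicts Lemma \ref{lem:topology}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:technical}}

Divide a unit cube of $\R^p$ into $L^p$ equal subcubes. The closed $1/L$-neighborhood of an affine subspace of dimension at most $d-1$ meets at most $C_pL^{d-1}$ of them, where $C_p$ depends only on $p$. Fix an integer $L\ge\max\{2,C_p\}$, and put
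\[
\eta=L^{-d}(pd)^{-(d-1)/2}.
\]
Fix $\rho$ for which Proposition \ref{prop:flat} holds with this $\eta$. This determines the fields $V_l$ and the neighborhood $B$.

Let $(h_\sigma)_{\sigma\in\Sigma}$ be as in the theorem. Choose $\lambda>0$ such that
\[
\|h_\sigma-h_{\sigma'}\|_{C^1}\le(\rho/\lambda)\,|\sigma-\sigma'|_\infty .
\]
For $\delta=L^{-n}\le\rho$, a \emph{box of level $n$} is a product of three grid cubes, of side $\lambda\delta$ in $\R^k$, of side $\delta$ in $\R^p$, and of side $\rho\delta$ in $\R^d$. It is the union of $L^{k+p+d}$ boxes of level $n+1$. Any two points of $\cD$ in the same box of level $n$ define a $\delta$-pair, and their $x$-coordinates are within $d\eps$ of each other.

We claim that the $a$-coordinates of the points of $\cD$ in one box of level $n$ lie within $\delta/L$ of an affine subspace of dimension at most $d-1$. Otherwise we could choose points $(\sigma_j,a_j,x_j)$ of $\cD$ in the box, for $0\le j\le d$, with each $a_j$, $j\ge1$, at distance more than $\delta/L$ from the affine span of the previous ones. Let $A$ be the matrix of Proposition \ref{prop:flat}. The product of its singular values is the $d$-dimensional volume spanned by its columns, so it exceeds $L^{-d}$. The entries of $A$ lie in $[-1,1]$, so each singular value is at most $\sqrt{pd}$. The smallest one is therefore at least $\eta$. This contradicts Proposition \ref{prop:flat} and proves the claim.

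It follows that a box of level $n$ contains at most
\[
L^k\cdot C_pL^{d-1}\cdot L^d\le L^{k+2d}
\]
boxes of level $n+1$ that meet $\cD$. Since $\cD$ is bounded, the number of boxes of level $n$ that meet it is at most a constant times $L^{n(k+2d)}$. Their diameters are a constant times $L^{-n}$. Hence the upper box dimension of $\cD$ is at most $k+2d$. \qed

\appendix

\section{Plaques for a pair of maps}\label{app:plaques}

We prove Lemma \ref{lem:plaques} by the Lyapunov--Perron method. The argument is standard (cf. \cite[\S5]{HPS}). We include it because we need constants that do not depend on $\rho$ or $\delta$.

\begin{proof}[Proof of Lemma \ref{lem:plaques}]
By \eqref{eq:PH} and \eqref{eq:b}, there is $\theta_1<1$ such that, for all $z\in M$ and $n\ge0$,
\begin{equation}\label{eq:dichotomy}
\|Dg^n(z)(I-P^u)\|\le C\theta_1^nb_n(z),\qquad \big\|(Dg^n|_{E^u_g(z)})^{-1}\big\|\le C\theta_1^n/b_n(z).
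\end{equation}
Let $\kappa_1>0$ be a small constant, and let $\pi$ be the nearest point projection of $\R^D$ onto the closed ball of radius $\kappa_1$ around $0$. Put $x_n=g^nx$ and
\[
F_n(w)=g'(x_n+\pi w)-g(x_n)-Dg(x_n)\pi w .
\]
By Lemma \ref{lem:pair}, we have $|F_n(0)|\le C\eps$, and $F_n$ is $C(\kappa_1+\delta)$-Lipschitz.

Consider the Banach space of sequences $w=(w_n)_{n\ge0}$ in $\R^D$ with finite norm $\|w\|=\sup_n|w_n|/b_n(x)$. For $\xi\in E^s_g(x)\oplus E^c_g(x)$, define
\begin{align*}
\Gamma(w)_n=Dg^n(x)\xi&+\sum_{j<n}Dg^{n-j-1}(x_{j+1})(I-P^u)F_j(w_j)\\
&-\sum_{j\ge n}\big(Dg^{j+1-n}|_{E^u_g(x_n)}\big)^{-1}P^uF_j(w_j).
\end{align*}
By \eqref{eq:dichotomy}, the operator applied to $F_j(w_j)$ has norm at most $C\theta_1^{|n-j|}b_n(x)/b_j(x)$. Since $b_j\ge1$, we get $\|\Gamma(0)\|\le C(|\xi|+\eps)$, and $\Gamma$ is $C(\kappa_1+\delta)$-Lipschitz. For small $\kappa_1$ and $\rho$, it has a unique fixed point $w$. This fixed point is $C$-Lipschitz in $\xi$, and it satisfies
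\begin{equation}\label{eq:fixed}
w_{n+1}=Dg(x_n)w_n+F_n(w_n),\qquad |w_n|\le C(|\xi|+\eps)\,b_n(x).
\end{equation}

The formula for $n=0$ reads $w_0=\xi+\zeta_x(\xi)$ with $\zeta_x(\xi)\in E^u_g(x)$. It shows that $|\zeta_x(0)|\le C\eps$ and that $\zeta_x$ is $C(\kappa_1+\delta)$-Lipschitz. We fix $\kappa_1$ so that this constant is at most $\frac1{10}$ for small $\rho$. Each coordinate of each iterate $\Gamma^i(0)$ is continuous in $(x,\xi)$, because the series converge locally uniformly. The iterates converge at a uniform rate, so $\zeta_x(\xi)$ is continuous in $(x,\xi)$.

Let
\[
D^+(x)=\{x+\xi+\zeta_x(\xi):\ \xi\in E^s_g(x)\oplus E^c_g(x)\}\subset\R^d .
\]
The splitting of $g$ at $x$ is $o(1)$-close to that of $f$ at $x_*$. So $D^+(x)$ is a $\frac14$-Lipschitz graph over $E^s_*\oplus E^c_*$. It depends continuously on $x$ and passes within $C\eps$ of $x$.

Finally, let $x'=x+w_0\in D^+(x)\cap U$, so that $|\xi|\le C|x'-x|$. If $|w_j|\le\kappa_1$ for all $j<n$, then \eqref{eq:fixed} gives $g'^nx'=x_n+w_n$, and the required estimate follows. Otherwise, \eqref{eq:fixed} and the monotonicity of $b_n$ give $C(|\xi|+\eps)b_n(x)\ge\kappa_1$. The estimate then holds with a larger constant, because $M$ is bounded.
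\end{proof}

\end{document}
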